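\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[$SU(N)$ lattice gauge theories with periodic couplings]{Failure of confinement and of the mass gap in four dimensional $SU(N)$ lattice gauge theories with periodic couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Four dimensional $SU(N)$ lattice gauge theory is conjectured to confine, and to have a mass gap, at every coupling. We show that both statements become false if the coupling constant in Wilson's action varies periodically from plaquette to plaquette. The couplings can all be arbitrarily large, and the theories are reflection positive. The main steps are (1) building a finite block in which entropy selects a nontrivial flat connection, and (2) reducing to a gauge theory whose group is the centralizer of that connection, which is either finite or a torus. The construction also disproves Griffiths' first inequality for $SU(N)$. The conjectures for constant couplings remain open.
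\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Wilson \cite{Wil} introduced lattice gauge theories in order to explain why quarks are confined. Two conjectures about them are central (see Sections 4 and 5 of Chatterjee's survey \cite{Ch18}, and Seiler's monograph \cite{Sei}). They say that in four dimensions, with gauge group $SU(N)$, at every coupling, Wilson loop expectations decay exponentially in the enclosed area, and correlations decay exponentially in the distance. Both are known at strong coupling \cite{OS,CNS}. At weak coupling both are open; see \cite{BCHZ} for a recent account.

Weak coupling is much better understood for other groups. If the group is finite, then Wilson loops decay with their perimeter, at a rate computed by Chatterjee \cite{Ch19} and Cao \cite{Cao}, and correlations decay exponentially \cite{AC}. If the group is $U(1)$, then there is a massless phase \cite{Guth,FS82}. The conjectures assert that $SU(N)$ never behaves in either of these ways.

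It is natural to ask which features of the model a proof could rest on. Many of the available tools, such as cluster expansions, reflection positivity and center symmetry, do not need the couplings of different plaquettes to be equal. For Abelian groups, Ginibre's inequality \cite{Gin} even shows that an area law at all constant couplings implies an area law for all bounded positive couplings. This paper shows that $SU(N)$ is different. With periodic positive couplings and no matter fields, it has a phase described by the finite gauge group $\Z_N$, and a phase described by the gauge group $U(1)^{N-1}$.

\subsection{Main results}

Let $G:=SU(N)$ with $N\ge2$, and let $s(g):=N-\Re\tr g$. Let $\Lambda$ be a box in $\Z^4$ or a discrete torus. An edge configuration $\sigma$ assigns $\sigma_{xy}=\sigma_{yx}^{-1}\in G$ to each directed edge of $\Lambda$. We write $\sigma_p$ for the ordered product around a plaquette $p$. Given couplings $J_p>0$, the lattice gauge theory is the probability measure
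\[
d\mu_{\Lambda,J}(\sigma)\propto\exp\Big(-\sum_pJ_p\,s(\sigma_p)\Big)\,d\sigma,
\]
where $d\sigma$ is product Haar measure. Expectations are written $\langle\cdot\rangle$. For a closed loop $\gamma$ of length $|\gamma|$, the Wilson loop variable $W_\gamma$ is the trace of the ordered product of $\sigma$ along $\gamma$. An \emph{observable} is a bounded function of finitely many edges which is invariant under the gauge transformations $\sigma_{xy}\mapsto g_x\sigma_{xy}g_y^{-1}$.

Given an integer $M$, a \emph{mirror} is a hyperplane $\{x_i=Mk-\frac12\}$ with $k\in\Z$. An \emph{$M$-pattern} is a partition of the plaquettes of $\Z^4$ into three classes, each invariant under reflection in every mirror. Such a pattern is invariant under translation by $2M\Z^4$. We set $J_p:=\beta_i$ on the $i$th class. A statement holds \emph{for $1\ll\beta_1\ll\beta_2\ll\beta_3$} if there are finite thresholds such that it holds whenever
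\[
\beta_1\ge b_1,\qquad \beta_2\ge b_2(\beta_1),\qquad\beta_3\ge b_3(\beta_1,\beta_2).
\]

An infinite volume limit has a \emph{mass gap} if there is $\mu>0$ such that for all continuous observables $O,O'$ there is $C<\infty$ with
\begin{equation}\label{eq:gap}
|\Cov(O,T_xO')|\le Ce^{-\mu|x|},\qquad x\in2M\Z^4.
\end{equation}
Here $T_x$ is translation by $x$. Finally, for $k,l\ge0$, let $\gamma_{k,l}$ be the boundary of the rectangle $[-1-Mk,Mk]\times[-1-Ml,Ml]$, placed in any of the six coordinate planes through the origin.

\begin{theorem}\label{thm:A}
For every $N\ge2$ there are $M$ and an $M$-pattern for which the following holds for $1\ll\beta_1\ll\beta_2\ll\beta_3$. The theories on the boxes $[-Mn,Mn-1]^4$ converge as $n\to\infty$. The limit has a mass gap, and there is $C<\infty$ such that for all even $k,l\ge2$,
\[
\langle W_{\gamma_{k,l}}\rangle\ge e^{-C|\gamma_{k,l}|}.
\]
In particular, the area law fails.
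\end{theorem}

\begin{theorem}\label{thm:B}
For every $N\ge2$ there are $M$ and an $M$-pattern for which the following holds for $1\ll\beta_1\ll\beta_2\ll\beta_3$. No subsequential limit of the theories on the tori $(\Z/4Mn\Z)^4$ has a mass gap.
\end{theorem}

The construction also has a consequence in finite volume.

\begin{prop}\label{prop:griffiths}
For every $N\ge2$ there are a box, positive couplings, and a plaquette $p$ such that $\langle\Re\tr\sigma_p\rangle<0$. As this expectation vanishes when all couplings are zero, Wilson loop expectations are not increasing functions of the couplings.
\end{prop}

\begin{remark}
The patterns depend only on $N$, and the smallest coupling $\beta_1$ may be as large as we like. However, the proofs need the ratios $\beta_2/\beta_1$ and $\beta_3/\beta_2$ to be large. We do not settle either conjecture for constant couplings, and we do not suggest that they are false. What we show is that neither can be proved by an argument which applies equally to periodic, reflection symmetric, positive couplings.
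\end{remark}

\begin{remark}
Chatterjee \cite{Ch21} proved that exponential decay of correlations under arbitrary boundary conditions implies the area law. Theorem \ref{thm:A} shows that for periodic couplings, a mass gap in one infinite volume state is not enough, even for $SU(N)$. The proof of Theorem \ref{thm:A} applies without change to the slab $\Z^3\times\{0,\dots,M-1\}$, for loops in the three infinite directions.
\end{remark}

\begin{remark}
The closest earlier results known to us need an additional ingredient. Borgs and Seiler \cite{BS} proved deconfinement for $SU(N)$ at high physical temperature, that is, with one short periodic direction. Massless and deconfined phases of theories with a Higgs field are discussed by Fradkin and Shenker \cite{FrSh}. On correlation inequalities, Sylvester \cite{Syl} showed that the general form of Ginibre's inequality fails for spins with three or more components.
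\end{remark}

We now outline the proofs. We cut $\Z^4$ into congruent blocks. In each block, the coupling $\beta_3$ is placed on a 2-complex whose fundamental group is a chosen finite group $\Gamma$. As $\beta_3\to\infty$, the field on this complex becomes flat, and so defines a homomorphism $\Gamma\to G$. All homomorphisms have the same energy. The winner is the one with the largest gauge orbit, that is, with the smallest centralizer $H$. In particular, the trivial homomorphism loses.

The coupling $\beta_2$ then forces all edges joining two neighboring blocks to be close to a single element of $H$. What remains is a gauge theory with group $H$ at inverse coupling $M^2\beta_1$, with a small perturbation. If $H$ is the center, then we use a cluster expansion in vortices. If $H$ is a maximal torus, then we remove the monopoles from the field strength, and show that the resulting closed 2-form is incompatible with a mass gap.

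Several ideas here come from physics. The selection by entropy is an instance of order by disorder \cite{VBCC}, and zero modes of flat connections on a torus are counted in \cite{CGJK}. That holonomies can play the role of a Higgs field is Hosotani's mechanism \cite{Hos}. The expansion in unitary gauge follows Osterwalder and Seiler \cite{OS}. The last step of Theorem \ref{thm:B} is a Goldstone argument, based on the view of the photon as the Goldstone boson of magnetic flux conservation \cite{GKSW}.

\section{Preliminaries}

\subsection{Discrete exterior calculus}

We use discrete forms and the exterior derivative $d$ as in Section 2 of \cite{Cao}.

\begin{lemma}\label{lem:poincare}
\textup{(a)} On a box, every closed 2-form with values in a finite Abelian group equals $dt$ for the same positive number of 1-forms $t$. Two 1-forms with the same derivative differ by a gauge transformation.

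\textup{(b)} Let $j$ be a real 1-chain with zero boundary, supported in a cube. Then $j$ is the boundary of a 2-chain in that cube, which depends linearly on $j$ and has coefficients bounded by $\|j\|_1$.
\end{lemma}

\begin{proof}
Part (a) is the Poincar\'e lemma; see Section 2 of \cite{Ch19}. For (b), join a corner of the cube to each vertex by moving in the four directions in order. Each edge, together with the paths to its two ends, bounds a strip of distinct plaquettes. Sum these strips with the coefficients of $j$.
\end{proof}

Applied on the dual lattice, part (b) gives primitives of finitely supported closed 3-forms.

\subsection{Cluster expansion}

By a \emph{cell} we mean a vertex, edge or plaquette of $\Z^4$, of a box, or of a torus. Two cells are adjacent if they lie in a common unit 4-cube. A \emph{polymer} is a finite nonempty connected set of cells. At most $C_0^n$ polymers of size $n$ contain a given cell, for an absolute constant $C_0$. Two polymers are compatible if their union is not connected. Given complex weights $w(X)$ in a finite volume, let $\Xi$ be the sum of $\prod_Xw(X)$ over all families of pairwise compatible polymers.

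\begin{theorem}[Koteck\'y and Preiss \cite{KP}]\label{thm:KP}
For every $\delta>0$ there is $\ep_0>0$ such that if $|w(X)|\le\ep_0^{|X|}$ for all $X$, then $\Xi\ne0$ and
\[
\log\Xi=\sum_Y\phi(Y),\qquad|\phi(Y)|\le\delta^{|Y|}.
\]
The sum is over polymers. The term $\phi(Y)$ is a holomorphic function of the weights $w(X)$ with $X\subseteq Y$, and is real if they are real.
\end{theorem}

Throughout, $\delta$ is a sufficiently small constant depending only on $N$.

Let $k_0$ be one plus the largest number of neighbors of a cell. Suppose that independent random variables are attached to the vertices and edges, and that $u_c$ depends only on those in the closure of the cell $c$. Any set $X$ of cells splits into $k_0$ classes of pairwise nonadjacent cells. Thus by H\"older's inequality and independence,
\begin{equation}\label{eq:holder}
\E\prod_{c\in X}|u_c|\le\prod_{c\in X}\|u_c\|_{k_0}.
\end{equation}
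We write $\|\cdot\|_*$ for the $L^{2k_0}$ norm.

\subsection{Reflection positivity}

Let $\theta$ be the reflection in a mirror, and suppose that $\Lambda$ and $J$ are invariant under $\theta$. Let $x,y$ be vertices next to the mirror on its positive side. A bounded $N\times N$ matrix valued function $U$ of the edges on the positive side is \emph{covariant} if gauge transformations act on it by $U\mapsto g_xUg_y^{-1}$. Write $\theta U(\sigma):=U(\sigma\circ\theta)$, and define
\[
(U,V):=\big\langle\tr\big(\sigma_{\theta x,x}\,U\,\sigma_{y,\theta y}\,(\theta V)^*\big)\big\rangle .
\]
For observables on the positive side, define $(O,O'):=\langle O\,\overline{\theta O'}\rangle$.

\begin{lemma}[Osterwalder and Seiler \cite{OS}]\label{lem:RP}
Both forms are Hermitian and positive semidefinite.
\end{lemma}

\begin{proof}
Use gauge invariance to set the edges crossing the mirror to $1$. On a torus, do the same at the antipodal mirror. The two sides are then coupled by a product of kernels $\exp(J_p\Re\tr(\sigma_{uv}\sigma_{\theta u,\theta v}^{-1}))$, each of which is positive semidefinite.
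\end{proof}

\section{The periodic couplings}

\subsection{Topological preliminaries}

Let $\Gamma$ be a finite group, let $\varphi:\Gamma\to G$ be a homomorphism, and let $H$ be the centralizer of $\varphi(\Gamma)$ in $G$. We call $(\Gamma,\varphi)$ \emph{dominant} if every homomorphism $\Gamma\to G$ not conjugate to $\varphi$ has a centralizer of strictly larger dimension than $H$. The next two lemmas are proved in the appendices.

\begin{lemma}\label{lem:reps}
There is a dominant pair for which $\varphi$ is irreducible, so that $H$ is the center of $G$. There is also a dominant pair for which $H$ is the group of diagonal matrices in $G$.
\end{lemma}

\begin{lemma}\label{lem:block}
For every finite group $\Gamma$ there are $m\ge3$, a connected 2-complex $K$ made of lattice cells of $B:=[0,m]^4$, and a $\Gamma$-valued edge configuration $\omega^\circ$ on $K$, with the following properties.
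\begin{enumerate}
\item $K$ contains every edge of $\partial B$.
\item $\omega^\circ$ is flat on $K$, and its holonomy is an isomorphism $\pi_1(K)\to\Gamma$.
\item In each of the eight facets of $B$, the holonomies of the loops based at a vertex make up all of $\Gamma$.
\item $\omega^\circ=1$ along the one dimensional faces of $B$.
\item Up to conjugation and inversion, every element of $\Gamma$ is the holonomy of a plaquette of $\partial B$.
\end{enumerate}
\end{lemma}

Fix a dominant pair, take $B,K,\omega^\circ$ from Lemma \ref{lem:block}, and let $\omega:=\varphi\circ\omega^\circ$. Let $\nu$ be the lattice gauge theory on $B$ with coupling $\beta_3$ on the plaquettes of $K$, and $\beta_1$ on all other plaquettes. The following lemma is where the non-Abelian nature of $G$ is used.

\begin{lemma}\label{lem:select}
Fix $\beta_1$. As $\beta_3\to\infty$, the distance from $\sigma|_K$ to the gauge orbit of $\omega$ tends to zero in $\nu$-probability.
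\end{lemma}

\begin{proof}
Let $S_K:=\sum_{p\in K}s(\sigma_p)$. The law of $\sigma|_K$ has density proportional to $e^{-\beta_3S_K}$ times a function whose positive upper and lower bounds depend only on $\beta_1$ and $B$.

The zeros of $S_K$ are the flat configurations. Their gauge orbits correspond to the conjugacy classes of homomorphisms $\varphi':\Gamma\to G$, and the stabilizer of a point on the orbit of $\varphi'$ is isomorphic to the centralizer of $\varphi'$. Thus $\omega$ lies on the unique orbit of largest dimension.

Let $\mathfrak g$ be the Lie algebra of $G$. We have $s(g)=\frac12\|g-1\|_{HS}^2$. Hence at a flat configuration, the kernel of the Hessian of $S_K$ is the space of $\mathfrak g$-valued 1-cocycles on $K$, with coefficients twisted by $\operatorname{Ad}\varphi'$. The tangent space of the orbit is the space of coboundaries. These spaces coincide, because $H^1(K;\mathfrak g)=H^1(\Gamma;\mathfrak g)=0$ for a finite group $\Gamma$.

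It follows that the orbits are isolated, hence finite in number, and that near each orbit, $S_K$ is comparable to the squared distance from it. The integral of $e^{-\beta_3S_K}$ over a small neighborhood of an orbit of codimension $r$ is therefore of order $\beta_3^{-r/2}$. The integral over the complement of these neighborhoods is exponentially small. So the orbit of smallest codimension carries all of the mass in the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:griffiths}]
Take $\varphi$ irreducible. Then $\sum_{g\in\Gamma}\tr\varphi(g)=0$, and so $\Re\tr\varphi(g)<0$ for some $g$. By Lemma \ref{lem:block}(5), some plaquette $p$ of $\partial B$ has $\Re\tr\omega_p<0$. By Lemma \ref{lem:select}, the $\nu$-expectation of $\Re\tr\sigma_p$ tends to this value.
\end{proof}

\subsection{Setup and notation}

Let $M:=m+1$. The mirrors cut $\Z^4$ into blocks $B_v:=Mv+B$. We regard the indices $v$ as the vertices of a \emph{coarse} lattice, whose edges and plaquettes are denoted by $e$ and $P$. The group generated by the mirror reflections acts simply transitively on the blocks. We use it to copy $K$, $\omega$ and $\nu$ to every block.

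An edge joining two blocks is a \emph{crossing edge}. A plaquette which is not inside a block has either two or four crossing edges. In the first case we call it a \emph{seam plaquette}, and in the second a \emph{corner plaquette}. Each coarse plaquette $P$ corresponds to $M^2$ corner plaquettes. The pattern is
\[
J_p:=\begin{cases}\beta_3&\text{if $p$ is in a copy of $K$},\\ \beta_2&\text{if $p$ is a seam plaquette},\\ \beta_1&\text{otherwise}.\end{cases}
\]
From now on, $\Lambda$ is a box or torus made of whole blocks.

Given $\sigma$, we draw two families of \emph{auxiliary variables}. First, independently for each $v$, draw $(g_x)_{x\in B_v}$ with density, relative to Haar measure, proportional to
\[
\exp\Big(-\beta_3\sum_{xy\subset\partial B_v}\|g_x^{-1}\sigma_{xy}g_y-\omega_{xy}\|_{HS}^2\Big).
\]
Let $\xi_v$ be the configuration $g_x^{-1}\sigma_{xy}g_y$ on $B_v$. For a positively oriented coarse edge $e=(v,w)$, let $D_e$ be the facet of $B_v$ which faces $B_w$. For $x\in D_e$, let $\bar x$ be its neighbor in $B_w$, and let $\zeta_e(x):=g_x^{-1}\sigma_{x\bar x}g_{\bar x}$.

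Second, independently for each $e$, draw $t_e\in H$ with density, relative to Haar measure on $H$, proportional to
\[
\exp\Big(-\beta_2\sum_{x\in D_e}s(t_e^{-1}\zeta_e(x))\Big).
\]
Let $\eta_e:=t_e^{-1}\zeta_e$. We regard $t$ as a 1-form on the coarse lattice with values in the Abelian group $H$, and we let $q:=dt$.

Gauge transformations act on $g$ by left multiplication, and leave $\xi,\eta,t$ unchanged. The rules for drawing $g$ and $t$ commute with gauge transformations and with the mirror reflections. Given $\sigma$, auxiliary variables belonging to disjoint sets of blocks are independent. By conditioning on $\sigma$, we see that Lemma \ref{lem:RP} also holds for functions of the edges and the auxiliary variables on the positive side.

The total action of the seam plaquettes over $e=(v,w)$ is $\beta_2S_e(\zeta_e,\xi_v,\xi_w)$, where
\[
S_e(\zeta,\xi,\xi'):=\sum_{xy\subset D_e}s\big(\xi_{xy}\,\zeta(y)\,(\xi'_{\bar x\bar y})^{-1}\zeta(x)^{-1}\big).
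\]
The total action of the corner plaquettes over $P$ is $\beta_1S_P$, where $S_P$ is a function of $\zeta_e=t_e\eta_e$ for the four edges of $P$. If these $\eta_e$ are identically $1$, then $S_P=M^2s(q_P)$. Define
\[
f_e:=\exp\big(-\beta_2\big[S_e(t_e\eta_e,\xi_v,\xi_w)-S_e(\eta_e,\omega,\omega)\big]\big).
\]

\begin{lemma}\label{lem:change}
There is a product measure for the variables $\xi_v,\eta_e$, with expectation $\E$, such that the law of $(\xi,\eta,t)$ has density proportional to
\begin{equation}\label{eq:density}
\prod_ef_e\prod_Pe^{-\beta_1S_P}
\end{equation}
relative to this measure times Haar measure for $t$. Under the product measure the following hold.
\begin{enumerate}
\item The law of $\eta_e$ depends only on $\beta_2$, and $\eta_e\to1$ in probability as $\beta_2\to\infty$.
\item For fixed $\beta_1$, we have $\xi_v\to\omega$ on $\partial B_v$ in probability as $\beta_3\to\infty$.
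\item The laws of $\xi_v$ and $\eta_e$ are invariant under conjugation by elements of $H$.
\end{enumerate}
Moreover, $f_e=1$ whenever $\xi_v,\xi_w$ agree with $\omega$ on the boundaries of their blocks.
\end{lemma}

\begin{proof}
Since neighboring blocks are mirror images, $\omega_{xy}=\omega_{\bar x\bar y}$ on $D_e$. Thus $S_e(\zeta,\omega,\omega)=0$ exactly when $\zeta(x)\omega_{xy}=\omega_{xy}\zeta(y)$ on all edges of $D_e$. By Lemma \ref{lem:block}(3), this forces $\zeta$ to commute with $\varphi(\Gamma)$ at one vertex, and hence to be a constant in $H$. Also $S_e(t\eta,\omega,\omega)=S_e(\eta,\omega,\omega)$ for $t\in H$, which gives the last assertion.

Let the reference law of $\xi_v$ be the law obtained by drawing a configuration from $\nu$, and then drawing $g$ as above. Let the reference law of $\eta_e$ be the law obtained by drawing $\zeta_e$ with density proportional to $e^{-\beta_2S_e(\zeta_e,\omega,\omega)}$, and then drawing $t_e$ as above. By invariance, in the first experiment $g$ is Haar distributed and independent of $\xi_v$. In the second, $t_e$ is Haar distributed and independent of $\eta_e$. Changing variables from $(\sigma,g,t)$ to $(\xi,\eta,g,t)$ preserves Haar measure, and the factors not accounted for by the reference laws are those in \eqref{eq:density}.

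By Laplace's principle, the two auxiliary densities concentrate on near minimizers of their exponents, uniformly in the remaining variables. So (1) follows from the description of the zeros of $S_e(\cdot,\omega,\omega)$, and (2) follows from Lemma \ref{lem:select}. Finally, (3) holds because $H$ is Abelian and commutes with $\omega$.
\end{proof}

\section{The case of a finite centralizer}

In this section $H$ is the center of $G$, which we identify with the $N$th roots of unity, and $\Lambda$ is a box. Cells and polymers refer to the coarse lattice.

\subsection{Setting up the cluster expansion}

As $t$ is central, $f_e$ does not depend on $t$, and $S_P$ depends on $t$ only through $q_P$. By Lemma \ref{lem:poincare}(a), we may replace the sum over $t$ by a sum over closed 2-forms $q$. The components of the support of $q$ are vortices, as in \cite{Cao}. Let
\[
u_v:=0,\qquad u_e:=f_e-1,\qquad u_P:=e^{-\beta_1S_P}-\ind(q_P=1).
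\]
Expand the product $\prod_e(1+u_e)\prod_P(\ind(q_P=1)+u_P)$. In each term, $q=1$ outside the set of cells at which $u$ was chosen. Different components of this set involve independent random variables, and no 3-cell contains plaquettes from two of them. So both the expectation and the constraint $dq=1$ factor over components. The total mass of \eqref{eq:density} is therefore proportional to $\Xi$, with weights
\begin{equation}\label{eq:w}
w(X):=\sum_{q}\E\prod_{c\in X}u_c.
\end{equation}
Here $q$ ranges over the closed 2-forms which equal $1$ outside $X$.

By a \emph{step} we mean either a matrix $\eta_e(x)^{\pm1}$, attached to the cell $e$, or the product of $\xi_v$ along a segment of a one dimensional face of $B_v$, attached to the cell $v$. Let $\ep:=\ep_0/4N$, with $\ep_0\le1$ as in Theorem \ref{thm:KP}.

\begin{lemma}\label{lem:small}
For $1\ll\beta_1\ll\beta_2\ll\beta_3$, we have $\|u_c\|_*\le\ep$ for all $c$ and $q$, and every entry of $h-1$ has $\|\cdot\|_*$ norm at most $\ep$, for every step $h$. Consequently $|w(X)|\le(N\ep)^{|X|}$.
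\end{lemma}

\begin{proof}
Choose $\beta_1$ so that $e^{-\beta_1M^2s(z)}<\ep$ for all $z\in H\setminus\{1\}$. By Lemma \ref{lem:change}(1) and bounded convergence, the claims for $u_P$ and $\eta_e$ hold once $\beta_2$ is large. For fixed $\beta_2$, the function $f_e$ is bounded and uniformly continuous. So the remaining claims hold once $\beta_3$ is large, by Lemmas \ref{lem:change}(2) and \ref{lem:block}(4). The bound on $w$ follows from \eqref{eq:holder}.
\end{proof}

We assume these bounds for the rest of the section.

\begin{prop}\label{prop:gap}
The expectation of every observable converges as the box $\Lambda$ increases to $\Z^4$. The limit does not depend on the sequence of boxes, and it has a mass gap.
\end{prop}

\begin{proof}
Let $O_1,O_2$ be observables. Let $A_i$ be the set of cells of a coarse box whose blocks contain the support of $O_i$. By gauge invariance, $O_i$ is a function of $\xi,\eta,t$ in $A_i$. It is also unchanged by gauge transformations which are central and constant on each block. So by Lemma \ref{lem:poincare}(a), it depends on $t$ only through $q$.

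Multiply \eqref{eq:density} by $(1+a_1O_1)(1+a_2O_2)$ and expand as before. In a term which contains $a_iO_i$, add $A_i$ to the set of chosen cells. This changes $w(X)$ only if $X$ contains $A_1$ or $A_2$. The new weights are at most $4(N\ep)^{|X|}\le\ep_0^{|X|}$, provided that $|a_i|$ is smaller than a constant depending only on $|A_i|$ and $\sup|O_i|$.

Now $\langle O_1\rangle=\partial_{a_1}\log\Xi$ and $\Cov(O_1,O_2)=\partial_{a_1}\partial_{a_2}\log\Xi$ at $a_1=a_2=0$. Only terms $\phi(Y)$ with $Y\supseteq A_1$ contribute to the first derivative, and those far from the boundary do not depend on $\Lambda$. Only terms with $Y\supseteq A_1\cup A_2$ contribute to the second. Both assertions follow from Theorem \ref{thm:KP} and Cauchy's estimate, since $C_0\delta<1$.
\end{proof}

As the measures are gauge invariant, they converge. The limit is invariant under the mirror reflections, and it satisfies Lemma \ref{lem:RP} for every mirror. We now let $\langle\cdot\rangle$ denote this limit.

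\subsection{Wilson loop expectation in terms of a product of matrices}

We treat loops in the $(1,2)$-plane; the other planes are handled in the same way. Let $\theta$ be the reflection in $\{x_1=-\frac12\}$. Let $U_k$ be the ordered product of $\sigma$ along the half of $\gamma_{k,l}$ in $\{x_1\ge0\}$, which runs from $x:=(0,-1-Ml,0,0)$ to $y:=(0,Ml,0,0)$. Then
\[
\langle W_{\gamma_{k,l}}\rangle=(U_k,U_k).
\]

Take $k=l\ge1$, and extend the half loop to a path from $\theta x$ to $\theta y$. Inside each block, this path stays on a one dimensional face. In the coarse lattice it runs along three sides of the rectangle $\Sigma:=[-1,l]\times[-l-1,l]$. Let $c_1,\dots,c_n$ be the coarse edges and vertices which it meets, in order and without the two end vertices. Thus $n\le Cl$. Let $h_i$ be the step which the path makes at $c_i$. Let $\tau$ be the product of $t$ around $\partial\Sigma$, so that $\tau=\prod_{P\in\Sigma}q_P$ with a suitable orientation. Define
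\[
\Pi:=\langle\tau\,h_1\cdots h_n\rangle .
\]
The trace of a long product of matrices could vanish by cancellation. The first of the following lemmas lets us work with a norm instead. All three are proved in Section \ref{sec:proofsA}.

\begin{lemma}\label{lem:trial}
We have $\langle W_{\gamma_{l,l}}\rangle\ge\|\Pi\|_{HS}^2$.
\end{lemma}

\begin{lemma}\label{lem:tau}
We have $|\langle\tau\rangle|\ge e^{-Cl}$.
\end{lemma}

\begin{lemma}\label{lem:matrix}
We have $\|\Pi\|_{op}\ge2^{-n}|\langle\tau\rangle|$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Use the first pair of Lemma \ref{lem:reps}. Convergence and the mass gap are given by Proposition \ref{prop:gap}. The three lemmas give $\langle W_{\gamma_{l,l}}\rangle\ge e^{-Cl}$.

Fix an even $l\ge2$, and let $w_k:=(U_k,U_k)$. By invariance under translation by $2M$, we have $(U_{k+2},U_{k-2})=w_k$ for $k\ge2$. So the Cauchy--Schwarz inequality gives $w_k^2\le w_{k-2}w_{k+2}$. Since $w_0\le N$, this log-convexity implies that for even $k\ge l$,
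\[
w_k\ge w_l\,(w_l/N)^{(k-l)/l}\ge e^{-C'k}.
\]
For $k\le l$, exchange the two directions.
\end{proof}

\subsection{Proofs}\label{sec:proofsA}

\begin{proof}[Proof of Lemma \ref{lem:trial}]
Let $z$ be the product of $t$ along the straight coarse path from the block of $x$ to the block of $y$. The function $V:=z\,g_x\Pi g_y^{-1}$ is covariant, and depends only on variables on the positive side. The product of $\sigma$ along the extended path is $g_{\theta x}h_1\cdots h_ng_{\theta y}^{-1}$, multiplied by the product of $t$ along three sides of $\Sigma$. The factor $\overline{\theta z}$ supplies the fourth side. Hence
\[
(U_l,V)=\langle\tau\tr(h_1\cdots h_n\Pi^*)\rangle=\|\Pi\|_{HS}^2 .
\]
Also $(V,V)\le\|\Pi\|_{HS}^2$, since multiplication by unitary matrices preserves the Hilbert--Schmidt norm. Now apply the Cauchy--Schwarz inequality for the form $(\cdot,\cdot)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tau}]
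Inserting $\tau$ multiplies each term of \eqref{eq:w} by the phase $\prod_{P\in\Sigma}q_P$. The resulting weights $w^\tau$ obey the same bound as $w$. So in infinite volume,
\[
\langle\tau\rangle=\exp\sum_Y\big(\phi^\tau(Y)-\phi(Y)\big).
\]

If $X$ does not meet $\Sigma$, then $w^\tau(X)=w(X)$. The same is true if $X$ meets $\Sigma$ but its distance from $\partial\Sigma$ exceeds $C|X|$, for a suitable absolute constant $C$. Indeed, there is then a square $\Sigma'\subseteq\Sigma$ whose interior contains the projection of $X$ to the plane of $\Sigma$. Consider the three dimensional box with base $\Sigma'$ and height $|X|+2$ in the third direction. Its five other faces avoid $X$, so a closed $q$ supported in $X$ has trivial product over $\Sigma'$.

Thus only those $Y$ within distance $C|Y|$ of $\partial\Sigma$ contribute. The exponent is bounded in absolute value by $Cl\sum_{r\ge1}r^4(C_0\delta)^r$.
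\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:matrix}]
It suffices to prove the bound in each large finite box. Let $\langle\cdot\rangle^\tau:=\langle\tau\,\cdot\rangle/\langle\tau\rangle$.

We first bound cumulants. For a nonempty $I\subseteq\{1,\dots,n\}$, let $\spn I:=\max I-\min I+1$. Choose an entry $y_i$ of $h_i-1$ for each $i\in I$. The joint cumulant of these entries is
\[
\kappa(I)=\Big(\prod_{i\in I}\partial_{a_i}\Big)\log\Big\langle\prod_{i\in I}(1+a_iy_i)\Big\rangle^\tau\Big|_{a=0}.
\]
The factor $1+a_iy_i$ replaces $u_{c_i}$ by $(1+u_{c_i})(1+a_iy_i)-1$. For $|a_i|\le1$, this has $L^{k_0}$ norm at most $3\ep$. So Theorem \ref{thm:KP} applies on the unit polydisc. Only those $Y$ which contain every $c_i$ with $i\in I$ contribute to $\kappa(I)$.

The distance along our path between two of its points is at most three times their $\ell^\infty$ distance. So any such $Y$ has $|Y|\ge\frac16\spn I$. By Cauchy's estimate,
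\begin{equation}\label{eq:kappa}
|\kappa(I)|\le\sum_{r\ge\frac16\spn I}(C_0\delta)^r\le\delta_1^{\spn I},
\end{equation}
where $\delta_1$ tends to zero with $\delta$.

Next, write $h_i=1+(h_i-1)$, expand the product, and express moments in terms of cumulants. This gives
\[
\langle h_1\cdots h_n\rangle^\tau=\sum_{\mathcal I}T(\mathcal I).
\]
Here $\mathcal I$ ranges over families of disjoint nonempty subsets of $\{1,\dots,n\}$. The matrix $T(\mathcal I)$ is obtained from $\prod_{I\in\mathcal I}\kappa(I)$ by contracting the matrix indices in the order of the path.

Link two members of $\mathcal I$ if their convex hulls intersect. The hulls in a linked component cover an interval, and different components give disjoint intervals. So $T(\mathcal I)$ is the ordered product of the matrices of its components. Let $R_{ij}$ be the sum of $T(\mathcal I)$ over linked families which cover exactly $[i,j]$, and put $r:=j-i+1$. Such a family has $\sum_I\spn I\ge r$, and each entry of $T(\mathcal I)$ is a sum of at most $N^r$ products of cumulants. At most $2^b$ sets have a given minimum and span $b$. Hence by \eqref{eq:kappa}, for small $\delta$,
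\[
\|R_{ij}\|_{op}\le N^{r+1}\delta_1^{r/2}\prod_{I\subseteq[i,j]}\big(1+\delta_1^{\spn I/2}\big)\le N^{2r}\delta_1^{r/2}e^r\le5^{-r}.
\]

Let $\Pi_j$ be the sum of $T(\mathcal I)$ over families contained in $[1,j]$. Then $\Pi_0=1$, and
\[
\Pi_j=\Pi_{j-1}+\sum_{i=1}^j\Pi_{i-1}R_{ij}.
\]
We claim that $\Pi_j$ is invertible, with $\|\Pi_j^{-1}\Pi_{j-1}\|_{op}\le2$. If this holds for all smaller indices, then $\|\Pi_{j-1}^{-1}\Pi_{i-1}\|_{op}\le2^{j-i}$, and so
\[
\|\Pi_{j-1}^{-1}\Pi_j-1\|_{op}\le\sum_{r\ge1}2^{r-1}5^{-r}=\tfrac13 .
\]
This proves the claim by induction. Therefore $\|\Pi_n^{-1}\|_{op}\le2^n$. To finish, note that $\Pi=\langle\tau\rangle\Pi_n$.
\end{proof}

\section{The case of a toral centralizer}

In this section $H$ is the diagonal subgroup of $G$. We fix a subsequential limit of the theories on the tori $(\Z/4Mn\Z)^4$. It is invariant under the mirror reflections, and it satisfies Lemma \ref{lem:RP}. The densities of the auxiliary variables depend continuously on $\sigma$, so the joint laws of $(\sigma,g,t)$ converge as well.

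\subsection{The mass gap in terms of two random forms}

The following two results are proved in Section \ref{sec:proofsB}. The first uses one more auxiliary variable for each coarse plaquette, drawn independently given $t$.

\begin{prop}\label{prop:forms}
For $1\ll\beta_1\ll\beta_2\ll\beta_3$ there are square integrable random real 2-forms $F,\Psi$ on the coarse lattice, jointly stationary under $2\Z^4$, with the following properties.
\begin{enumerate}
\item $dF=0$.
\item For every finitely supported real 1-form $a$ and every $P$,
\[
\sum_{P'}\Cov(F_P,\Psi_{P'})\,(da)_{P'}=(da)_P .
\]
\item For every $r$, each of $F_P,\Psi_P$ is within $Ce^{-cr}$ in $L^2$ of a gauge invariant function of the auxiliary variables within distance $r$ of $P$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:uniform}
Suppose that \eqref{eq:gap} holds. Then there is $C$ with the following property. If $O,O'$ are square integrable, local, gauge invariant functions of the edges and auxiliary variables, whose supports are separated by a coordinate slab of width $L$, then
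\[
|\Cov(O,O')|\le Ce^{-\mu L}\|O\|_2\|O'\|_2.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Use the second pair of Lemma \ref{lem:reps}, and suppose that there is a mass gap. Apply Proposition \ref{prop:forms}(3) with $r$ equal to a quarter of the distance between $P$ and $P'$. By Lemma \ref{lem:uniform}, $\Cov(F_P,\Psi_{P'})$ decays exponentially in this distance. Thus
\[
\mathcal C(P,P'):=\frac1{16}\sum_{v\in\{0,1\}^4}\Cov(F_{P+v},\Psi_{P'+v})
\]
is a summable, translation invariant kernel on 2-forms. Its Fourier symbol $\widehat{\mathcal C}(k)$ is a $6\times6$ matrix which is continuous in $k$. By (1) and (2), we have $d\,\mathcal C=0$ and $\mathcal C\,d=d$.

At $k=\lambda u$, the symbol of $d$ is $i\lambda\,u\wedge\cdot+O(\lambda^2)$. Divide both identities by $\lambda$, and let $\lambda\to0$. For all vectors $u,u'$ and all 2-vectors $w$, we obtain
\[
u\wedge\widehat{\mathcal C}(0)w=0,\qquad\widehat{\mathcal C}(0)(u\wedge u')=u\wedge u'.
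\]
The first identity says that $\widehat{\mathcal C}(0)$ is zero, and the second says that it is the identity. This is a contradiction.
\end{proof}

\subsection{Proofs}\label{sec:proofsB}

\begin{proof}[Proof of Lemma \ref{lem:uniform}]
By conditioning on $\sigma$, and by density in $L^2$, it suffices to treat real, centered, continuous observables. Bounded values of $L$ are covered by the Cauchy--Schwarz inequality.

Let $O$ be supported on the positive side of a mirror, and let $T$ be the translation by $2M$ away from that mirror. By Lemma \ref{lem:RP}, the numbers $c_j:=(T^jO,T^jO)$ are nonnegative. Since $c_j=(T^{j+1}O,T^{j-1}O)$, they satisfy $c_j^2\le c_{j-1}c_{j+1}$. By \eqref{eq:gap}, we have $c_j\le C_Oe^{-4\mu Mj}$. Log-convexity improves this to
\[
c_j\le c_0e^{-4\mu Mj}\le\|O\|_2^2\,e^{-4\mu Mj}.
\]
Now choose a mirror within distance $M$ of the middle of the slab, and apply the Cauchy--Schwarz inequality for $(\cdot,\cdot)$.
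\end{proof}

We next integrate out $\xi$ and $\eta$. Let $\partial_e$ denote the derivative at $\lambda=0$ along
\[
t_e\mapsto t_e\operatorname{diag}(e^{i\lambda},e^{-i\lambda},1,\dots,1).
\]

\begin{lemma}\label{lem:eff}
Fix $\beta_1$. For $\beta_1\ll\beta_2\ll\beta_3$, the law of $t$ on the torus has density proportional to
\begin{equation}\label{eq:eff}
\exp\Big(-\beta_1M^2\sum_Ps(q_P)+\sum_Y\phi_Y(t)\Big).
\end{equation}
Each $\phi_Y$ is real and smooth, and depends only on the $t_e$ with $e$ in the closure of $Y$. It is invariant under $H$-valued gauge transformations of the coarse lattice, and it satisfies $|\phi_Y|,|\partial_e\phi_Y|\le\delta^{|Y|}$.
\end{lemma}

\begin{proof}
Let $f_P:=\exp(-\beta_1[S_P-M^2s(q_P)])$. By Lemma \ref{lem:change}, we must show that the logarithm of $\E\prod_ef_e\prod_Pf_P$ has the form $\sum_Y\phi_Y$.

Write $s(g)=N-\frac12\tr(g+g^{-1})$. Then $f_e$ and $f_P$ extend holomorphically to complex diagonal matrices $t_e$ of determinant one. We restrict their entries to have modulus in $[e^{-1},e]$, which is a compact set of matrices. For all such $t$, we have $f_P=1$ when $\eta=1$, and $f_e=1$ when $\xi=\omega$ on the boundaries of the blocks.

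By Lemma \ref{lem:change}(1) and (2), choosing first $\beta_2$ and then $\beta_3$ large gives $\|f_c-1\|_*\le\ep_0$ for all $c$, uniformly in $t$. By \eqref{eq:holder}, Theorem \ref{thm:KP} applies to the weights $w(X):=\E\prod_{c\in X}(f_c-1)$, where $f_v:=1$. Cauchy's estimate on $|\lambda|\le1$ bounds $\partial_e\phi_Y$.

For $z_v\in H$, each $f_c$ is unchanged by the simultaneous substitutions
\[
t_{vw}\mapsto z_vt_{vw}z_w^{-1},\qquad\xi_v\mapsto z_v\xi_vz_v^{-1},\qquad\eta_{vw}\mapsto z_w\eta_{vw}z_w^{-1}.
\]
By Lemma \ref{lem:change}(3), each $w(X)$ is therefore gauge invariant, and hence so is each $\phi_Y$.
\end{proof}

For fixed $Y$, the function $\phi_Y$ is the same on all large tori. The interaction in \eqref{eq:eff} is continuous and absolutely summable. So in our limit, $t$ is a Gibbs field for this interaction.

Call $P$ \emph{bad} if $s(q_P)>1-\cos1$.

\begin{lemma}\label{lem:peierls}
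Let $\ep_1>0$. For $1\ll\beta_1\ll\beta_2\ll\beta_3$, the probability that all plaquettes of a finite set $A$ are bad is at most $\ep_1^{|A|}$.
\end{lemma}

\begin{proof}
The event is open, so it suffices to work on a torus. Partition the torus into cubes of $2^4$ blocks. The number of cubes along each side is even; let $n'$ be their total number. Call a cube bad if one of its $24$ coarse plaquettes is bad. This event is gauge invariant, and it is carried to the corresponding event by reflection in the walls of the cubes.

By Lemma \ref{lem:RP}, the chessboard estimate of \cite{FILS} applies. It says that any $j$ given cubes are all bad with probability at most $\rho^{j/n'}$, where $\rho$ is the probability that every cube is bad.

We bound $\rho$ using \eqref{eq:eff}, in which $|\sum_Y\phi_Y|\le Cn'$. The numerator is at most $\exp(Cn'-\beta_1(1-\cos1)n')$. Restricting every $t_e$ to a ball of radius $\beta_1^{-1/2}$ about the identity shows that the denominator is at least $(C\beta_1)^{-Cn'}$. Here $C$ depends only on $N$ and $M$. So $\rho^{1/n'}$ tends to zero as $\beta_1\to\infty$, uniformly in the other parameters.

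There are $16$ shifts of the partition, and every plaquette lies in a cube of one of them. So for some shift, at least $|A|/(16\cdot24)$ cubes contain a plaquette of $A$. This gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:forms}]
We first lift the first diagonal entry of $q$ to a real 2-form. Let $\psi$ be a smooth even function which is supported in $[-\frac{3\pi}2,\frac{3\pi}2]$ and positive on $[-\pi,\pi]$. Let
\[
\chi(x):=\frac{\psi(x)^2}{\sum_{n\in\Z}\psi(x+2\pi n)^2}.
\]
Given $t$, independently for each $P$, choose $\Theta_P$ among the real solutions of $e^{i\Theta_P}=(q_P)_{11}$, with probability $\chi(\Theta_P)$. The variables $\Theta_P$ are bounded. Since $\sqrt\chi$ is Lipschitz, the variable $(\chi'/\chi)(\Theta_P)$ is square integrable. If $P$ is not bad, then $|\Theta_P|\le1$.

\emph{The form $F$.} The 3-form $d\Theta$ is closed and bounded, and takes values in $2\pi\Z$. As $6<2\pi$, it vanishes on every 3-cell with no bad face. Split its support into clusters, joining two 3-cells if they lie in a common 4-cell. The restriction of $d\Theta$ to each cluster is closed.

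A cluster with at least $r$ cells contains a connected set of $r$ cells, and these have at least $r/4$ bad faces in total. So by Lemma \ref{lem:peierls} with small $\ep_1$, a given 3-cell lies in such a cluster with probability at most $e^{-r}$.

For a cluster of size $r$, Lemma \ref{lem:poincare}(b) on the dual lattice gives a primitive of the restriction of $d\Theta$. It is bounded by $Cr$, and supported within distance $Cr$ of the cluster. We choose it by a translation covariant rule. Let $F$ be $\Theta$ minus the sum of these primitives. Then $dF=0$, and $F-\Theta$ is a function of $d\Theta$. The tail bound shows that $F_P\in L^2$. Dropping the clusters of size greater than $cr$ gives (3) for $F$.

\emph{The form $\Psi$.} By gauge invariance, the 1-chain $e\mapsto\partial_e\phi_Y$ has zero boundary. By Lemma \ref{lem:poincare}(b), it is the boundary of a 2-chain $\Psi^Y$. This chain is bounded by $C|Y|\delta^{|Y|}$, and supported within distance $C|Y|$ of $Y$. We again use a translation covariant rule. Define
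\[
\Psi_P:=\beta_1M^2\big(\Im(q_P)_{11}-\Im(q_P)_{22}\big)-\frac{\chi'}{\chi}(\Theta_P)-\sum_Y\Psi^Y_P .
\]
The sum converges uniformly, and dropping the $Y$ of size greater than $cr$ gives (3) for $\Psi$. Both forms are stationary under $2\Z^4$.

\emph{Integration by parts.} Given $a$, consider the flow
\[
t_e\mapsto t_e\operatorname{diag}(e^{i\lambda a_e},e^{-i\lambda a_e},1,\dots,1),\qquad\Theta\mapsto\Theta+\lambda\,da .
\]
It moves only the $t_e$ with $a_e\ne0$, and the $\Theta_P$ of plaquettes containing such edges. Condition on all other $t_e$ and $\Theta_P$. The flow preserves the product of Haar measure for $t$ and counting measure for the lifts. Relative to this measure, the conditional density is given by \eqref{eq:eff} times $\prod_P\chi(\Theta_P)$. It is $C^1$, and its logarithmic derivative along the flow is $-\sum_{P'}\Psi_{P'}(da)_{P'}$.

The flow fixes $d\Theta$, and hence it fixes $F-\Theta$. So the derivative of $F_P$ along the flow is exactly $(da)_P$. Integrating by parts gives
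\[
\Big\langle\sum_{P'}\Psi_{P'}(da)_{P'}\Big\rangle=0,\qquad\Big\langle F_P\sum_{P'}\Psi_{P'}(da)_{P'}\Big\rangle=(da)_P .
\]
For the second identity, we first truncate the flow invariant variable $F_P-\Theta_P$, and then pass to the limit in $L^2$. This proves (2).
\end{proof}

\appendix
\numberwithin{theorem}{section}

\section{}

This appendix contains the representation theory.

\begin{proof}[Proof of Lemma \ref{lem:reps}]
Two homomorphisms into $SU(N)$ which are equivalent as representations are conjugate in $SU(N)$. By Schur's lemma, the centralizer of an irreducible one is the center. The centralizer of a reducible one contains a circle. So for the first pair, it suffices to find a group with exactly one irreducible representation of dimension $N$, and to check that its determinant is one.

Take the quaternion group of order $8$ for $N=2$, the group $A_4$ for $N=3$, the group $A_5$ for $N=4,5$, and the group $A_{N+1}$ for $N\ge6$. Uniqueness can be read from the character tables in the first four cases. In the last case it is the classical fact that for $n\ge7$, the standard representation is the only irreducible representation of $A_n$ of dimension $n-1$; see Section 2.5 of \cite{JK}. The first two groups are subgroups of $SU(2)$ and $SO(3)$, and the others are perfect. So the determinant is one.

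For the second pair, let $\Gamma$ be cyclic of order $n$, where $n$ is whichever of $N,N+1$ is odd. A homomorphism corresponds to an element $g\in SU(N)$ with $g^n=1$. Its centralizer has dimension $N-1$ if its eigenvalues are distinct, and larger dimension otherwise. Since $n$ is odd, the product of all $n$th roots of unity is $1$. So if the eigenvalues are distinct, then they are all of these roots when $n=N$, and all except $1$ when $n=N+1$. In both cases there is exactly one such conjugacy class, and we take a diagonal representative.
\end{proof}

\section{}

This appendix contains the construction of the block.

\begin{proof}[Proof of Lemma \ref{lem:block}]
We start in three dimensions. For each of the six sides of $[0,1]^3$ and each $g\in\Gamma$, choose a small closed axis parallel square in the cube, labeled by $g$ and given a transverse orientation. The square is perpendicular to that side. It meets the boundary of the cube in exactly one of its four edges, which lies in the interior of the side. We take the squares pairwise disjoint.

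The other three edges of each square form an arc. Let $X$ be the complement of these arcs in the cube. To a loop in $X$, assign the ordered product of the labels of the squares which it crosses, inverting a label when the crossing is negative. This defines a homomorphism $\pi_1(X)\to\Gamma$. It is onto, and remains so when restricted to the loops in any one side.

The kernel has finite index in a finitely generated group, so it is finitely generated. By general position, there is an embedded finite connected graph $c$ in the interior of $X$, with degrees at most three, whose fundamental group maps onto this kernel.

We now discretize. We may choose the squares so that, for arbitrarily large $m$, scaling by $m$ turns the arcs into paths of the dual lattice. To arrange this, let all coordinates of their corners, other than $0$ and $1$, be odd multiples of $1/2m_0$, and let $m$ be an odd multiple of $m_0$. Let $Q$ be the complex of all lattice cells of $[0,m]^3$ which avoid the scaled arcs. It contains every edge, and it is a deformation retract of the scaled copy of $X$. For large $m$, we may take $c$ to be made of lattice edges in $[1,m-1]^3$.

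Let $\omega^\circ$ be $g^{\pm1}$ on an edge which crosses a square labeled $g$, and $1$ on all other edges. This configuration is flat on $Q$, and its holonomy is the homomorphism above. Let $Q'$ be the intersection of $Q$ with the boundary of $[0,m]^3$. It is connected. Let $K$ be the 2-skeleton of
\[
\big(Q\times\{0,m\}\big)\cup\big(Q'\times[0,m]\big)\cup\big(c\times([0,1]\cup[m-1,m])\big)\cup\big([1,m-1]^3\times\{1,m-1\}\big).
\]
Property (1) is clear.

Consider the part of $K$ formed by $Q\times\{0\}$, $c\times[0,1]$ and $[1,m-1]^3\times\{1\}$. It is obtained by joining $Q$ to a simply connected complex along the connected graph $c$. By the Seifert--Van Kampen theorem, its fundamental group is $\pi_1(Q)$ modulo the kernel, which is $\Gamma$. The same holds for the mirror image of this part at the top. The two parts are joined along $Q'\times[0,m]$, and $\pi_1(Q')$ maps onto both copies of $\Gamma$ by the same homomorphism. A second application of the theorem gives $\pi_1(K)=\Gamma$.

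Copy $\omega^\circ$ to the horizontal edges of $\partial B$ at all heights, and set it to $1$ on the vertical edges of $\partial B$. Its holonomy on $c$ is trivial, so it extends to a flat configuration on $K$. This gives (2). Each facet of $B$ contains a copy of a side of $[0,m]^3$, which gives (3). The squares avoid the one dimensional faces of the cube, which gives (4). A boundary plaquette containing an end of the arc labeled $g$ has holonomy $g^{\pm1}$, which gives (5).
\end{proof}

\section*{Index of notation}

\noindent
\begin{tabular}{ll}
$s(g)$ & Plaquette action $N-\Re\tr g$\\
$\Gamma,\varphi,H$ & Dominant pair and its centralizer\\
$B,K,\omega$ & Block, its 2-complex, and the selected flat configuration\\
$M$ & Distance between mirrors, equal to $m+1$\\
$v,e,P$ & Vertices, edges and plaquettes of the coarse lattice\\
$g,\xi$ & Random gauge transformation and transformed block configuration\\
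$t,q,\eta$ & Coarse $H$-valued gauge field, its derivative, and the remainder\\
$X,Y$ & Polymers\\
$\tau,h_i,\Pi$ & Central Wilson loop, steps, and their expected product\\
$\Theta,F,\Psi$ & Lifted flux, its closed version, and the conjugate 2-form
\end{tabular}

\end{document}
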